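\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Sob}{\mathcal{H}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\pa}{\partial}
\newcommand{\tw}{\widetilde{\partial}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Waves at the Kerr--AdS Cauchy horizon]{Boundedness of waves at the Cauchy horizon of almost every Kerr--AdS black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Klein--Gordon fields are studied inside rotating Kerr--AdS black holes satisfying the Hawking--Reall bound, with a reflecting condition at the conformal boundary. For every value of the rotation parameter, and every black hole mass outside a set of Hausdorff dimension zero, all regular solutions are bounded and extend continuously to the Cauchy horizon. This proves a conjecture of Kehle. The exceptional parameters are characterized exactly, and for each of them the generic solution blows up. They are residual on every line of fixed rotation. The results hold for all field masses above the Breitenlohner--Freedman bound under the Dirichlet condition, and under Neumann or Robin conditions whenever the energy is positive.
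\end{abstract}

\maketitle

\section{Introduction}

Mode analysis on asymptotically anti-de Sitter spacetimes, for which Gannot \cite{Gan1} provided an elliptic theory, is meant to describe the late-time behavior of linear fields. For a rotating black hole this behavior decides what happens at the Cauchy horizon, and so bears on strong cosmic censorship. Consider a Kerr--AdS metric $g$ with cosmological constant $-3$, mass $M$, and rotation parameter $0<a<1$. Its event horizon $r=r_+$ is assumed to satisfy the Hawking--Reall bound $r_+^2>a$, without which there can be growing modes \cite{Dol}. The equation studied here is
\begin{equation}\label{eq:KG}
(\Box_g-\mu)\psi=0,\qquad \mu=\nu^2-9/4,\quad \nu>0,
\end{equation}
with the Dirichlet condition at infinity. When $0<\nu<1$, Neumann and Robin conditions are allowed as well, provided the energy is positive. The linear analogue of the $C^0$ formulation of strong cosmic censorship asserts that for generic $(a,M)$, generic solutions of \eqref{eq:KG} are unbounded at the Cauchy horizon.

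The corresponding assertion is false on Kerr \cite{Fra,Hin} and on slowly rotating Kerr--de Sitter \cite{HV}, because waves decay at an integrable rate along the event horizon. The nonlinear counterpart on Kerr is the theorem of Dafermos--Luk \cite{DL}. On Kerr--AdS the decay is only logarithmic \cite{HS1,HS2}, and there are quasinormal frequencies exponentially close to the real axis \cite{Gan3}. Kehle \cite{Keh2} discovered that these frequencies can resonate with the rotation of the Cauchy horizon. For $\nu=1/2$ and the Dirichlet condition, he proved that generic solutions blow up for a set of parameters which is Baire generic but Lebesgue null. He conjectured \cite[Conjecture 6]{Keh2} that for Lebesgue almost every $(a,M)$, all solutions with smooth compactly supported data remain bounded.

This paper proves the conjecture in a stronger form. The following statements hold for each $\nu$ and each boundary condition as above; they are the content of Theorems \ref{theo:alternative} and \ref{theo:main}.
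\begin{enumerate}\itemsep6pt
\item For every $a$, and every $M$ outside a set of Hausdorff dimension zero, all regular solutions are bounded in the black hole and extend continuously to the Cauchy horizon. Regular solutions include those with smooth compactly supported data.
\item There is an exact criterion. To each $(a,M)$ is associated a sequence $w_j$ of normalized solutions of the radial equation in the exterior. If $\|w_j\|_{L^2}$ grows at most polynomially in $j$, then all regular solutions are bounded and continuous. Otherwise the generic regular solution blows up on every sphere of the Cauchy horizon.
\item For every $a$ and a residual set of $M$, blow-up occurs for compactly supported data. Thus the exceptional set in (1) cannot be removed.
\end{enumerate}
The linear $C^0$ formulation of strong cosmic censorship on Kerr--AdS is therefore false when genericity of the parameters is understood in the sense of measure, although it is true in the sense of category.

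The proof rests on two observations. The first is a conservation law. The $w_j$ are the radial parts of solutions which are invariant under the Killing generator of the Cauchy horizon, and Section \ref{sect:states} continues them across the event horizon as distributions. In Section \ref{sect:interior} they are paired with $\psi$ through the Klein--Gordon current. This bounds the $j$th angular component of $\psi$, up to the Cauchy horizon, by $1+\|w_j\|_{L^2}$ times a rapidly decreasing sequence. No rate of decay for $\psi$ is required.

The second observation, in Section \ref{sect:mass}, is a monotonicity property. The norm of $w_j$ can be large only if a certain self-adjoint Bessel operator has a small eigenvalue. Increasing $M$ narrows the light cones and also speeds up the rotation of the Cauchy horizon. Both effects lower every eigenvalue, and the total speed has a uniform lower bound. The small divisor problem is thereby solved without any asymptotic description of the trapped frequencies.

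Several ideas come from earlier work. The significance of the Cauchy horizon frequency goes back to Kehle--Shlapentokh-Rothman \cite{KS} and to Kehle's proof of boundedness on Reissner--Nordstr\"om--AdS \cite{Keh1}, where that frequency is not trapped. The resonance mechanism on Kerr--AdS, and the idea of tuning the parameters to a quasimode frequency, are from \cite{Keh2}. Statement (3) extends the main theorem of that paper to all $\nu$, to other boundary conditions, and to each fixed $a$. In spherical symmetry, Luk--Oh \cite{LO} used a conservation law at zero frequency to reach the Cauchy horizon, and Kehle--Van de Moortel \cite{KV} showed that oscillation along the event horizon can substitute for integrability. Removing small divisors by varying a monotone parameter is familiar from the Wegner estimate \cite{Weg}; compare also the resolvent bounds for most frequencies of Lafontaine--Spence--Wunsch \cite{LSW}. The function spaces are those of Warnick \cite{War1} and Gannot \cite{Gan1}.

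All of the results concern linear scalar fields. No claim is made about the Einstein equations.

\section{Preliminaries}\label{sect:prelim}

\subsection{Kerr--AdS metrics}\label{subsect:metric}
Let
\begin{gather*}
\Delta=(r^2+a^2)(1+r^2)-2Mr,\qquad \Delta_\theta=1-a^2\cos^2\theta,\\
\rho^2=r^2+a^2\cos^2\theta,\qquad \Xi=1-a^2.
\end{gather*}
In Boyer--Lindquist coordinates the dual metric is given by
\[
\rho^2g^{-1}=-\frac{W^2}{\Delta}+\Delta\,\pa_r^2+\Delta_\theta\,\pa_\theta^2+\frac{(a\sin^2\theta\,\pa_t+\Xi\pa_\phi)^2}{\Delta_\theta\sin^2\theta},\qquad W=(r^2+a^2)\pa_t+a\Xi\pa_\phi.
\]
The function $(r^2+a^2)(1+r^2)/r$ is strictly convex on $r>0$, and its minimum is attained in $r<a$. Hence the parameters satisfying the Hawking--Reall bound form the set
\[
\Par=\{(a,M):0<a<1,\ 2M>\sqrt a\,(1+a)^2\}.
\]
On $\Par$ the convex polynomial $\Delta$ has two simple positive roots $r_\pm$, and
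\begin{equation}\label{eq:roots}
r_-<a<\sqrt a<r_+,\qquad \pa_Mr_-<0.
\end{equation}
The horizons $r=r_\pm$ are generated by the Killing fields
\[
K_\pm=\pa_t+\omega_\pm\pa_\phi,\qquad \omega_\pm=\frac{a\Xi}{r_\pm^2+a^2}.
\]

Let $\mathcal M$ be the Kruskal extension across $r=r_+$, on which $r>r_-$. It contains two exteriors, a black hole region $\mathcal B$, and a white hole region. Let $\Sigma$ be the slice $\{t=0\}$ through both exteriors and the bifurcation sphere.

Fix a smooth function $\zeta(r)$, equal to one for $r\le r_++1$ and to zero for $r\ge r_++2$. In the right exterior set
\[
t^*=t-\int_r^\infty\frac{\zeta\,(r^2+a^2)}{\Delta}\,dr,\qquad \phi^*=\phi-\int_r^\infty\frac{\zeta\, a\Xi}{\Delta}\,dr.
\]
These \emph{star coordinates} extend across the future event horizon and cover $\mathcal B$. Fix $r_0\in(r_-,r_+)$, which will be taken close to $r_+$ in Proposition \ref{prop:decay}. The Boyer--Lindquist coordinates in $\mathcal B$ are normalized so that $(t,\phi)=(t^*,\phi^*)$ on $r=r_0$. There is an isometry of $\mathcal M$ which exchanges the exteriors and acts on $\mathcal B$ by $(t,\phi)\mapsto(-t,-\phi)$, so statements about the right exterior have counterparts on the left.

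In $\mathcal B$, introduce
\[
s=\int_{r_0}^r\frac{dr}{\Delta},\qquad \tau=\frac{t}{r_-^2+a^2},\qquad \phi_-=\phi-\omega_-t,\qquad \kappa=-\Delta'(r_-)>0.
\]
The region $r\le r_0$ is $s\ge0$, and there both $r-r_-$ and $|\Delta|$ are comparable to $e^{-\kappa s}$. The functions $U_\pm=-e^{-\kappa(s\pm\tau)/2}$, together with $(\theta,\phi_-)$, are Kruskal coordinates for the inner horizon. The \emph{Cauchy horizon} is the boundary $\{U_+U_-=0\}$ of $\mathcal B=\{U_\pm<0\}$.

\subsection{The Klein--Gordon operator}
Equation \eqref{eq:KG} is $L\psi=0$, where
\begin{gather*}
L=-\rho^2(\Box_g-\mu)=-\pa_r\Delta\pa_r+\Delta^{-1}W^2+\mu r^2+Q,\\
Q=-\frac1{\sin\theta}\pa_\theta\,\Delta_\theta\sin\theta\,\pa_\theta-\frac{(a\sin^2\theta\,\pa_t+\Xi\pa_\phi)^2}{\Delta_\theta\sin^2\theta}+\mu a^2\cos^2\theta.
\end{gather*}
In star coordinates $W$ and $Q$ keep their form, and
\begin{equation}\label{eq:Lstar}
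L=-\pa_r\Delta\pa_r-\pa_r\,\zeta W-\zeta W\pa_r+(1-\zeta^2)\Delta^{-1}W^2+\mu r^2+Q.
\end{equation}
Carter's operator $Q$ \cite{Car} is smooth on $\RR\times\Sph$ and commutes with $L$.

A \emph{tangential derivative} $\Gamma$ is a product, possibly empty, of copies of $\pa_t$ and of rotation fields on $\Sph$. The operator $Q-\pa_t^2$ is elliptic on $\RR\times\Sph$. Thus $L^2$ estimates on unit time intervals for all the functions $\pa_t^iQ^k\psi$ imply estimates, pointwise in time, for all $\Gamma\psi$. This will be called \emph{commuting}.

\subsection{Boundary conditions}\label{subsect:bc}
Square integrability refers to $dr$, to the round measure $d\sigma$ on $\Sph$, and to their products with $dt$. Let
\[
h=r^{\nu-3/2},\qquad \tw u=h\,\pa_r(u/h),\qquad V=\mu r^2-(\Delta h')'/h.
\]
Then $-\pa_r\Delta\pa_r+\mu r^2=\tw^*\Delta\tw+V$. The function $V$ and its derivatives in $(a,M)$ are bounded as $r\to\infty$. For $R>0$, let $\Sob^1(R)$ be the Hilbert space with norm
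\[
\|u\|^2_{\Sob^1(R)}=\int_R^\infty\!\!\int_{\Sph}\big(r^4|\tw u|^2+|\nabla_{\Sph}u|^2+|u|^2\big)\,d\sigma\,dr.
\]
The substitution $x=1/r$, $u\mapsto ru$ identifies this with the twisted Sobolev space of \cite[Section 4]{Gan1}. When $0<\nu<1$, the weighted traces defined there become
\[
\gamma_-u=\lim_{r\to\infty}u/h,\qquad \gamma_+u=-\lim_{r\to\infty}r^{1+2\nu}\pa_r(u/h).
\]

One of the following conditions is fixed throughout, independently of $(a,M)$.
\begin{enumerate}\itemsep6pt
\item \emph{Dirichlet.} The form domain $\Sob^1_\bullet$ is the closure in $\Sob^1$ of the functions vanishing for large $r$. It equals $\ker\gamma_-$ if $\nu<1$, and all of $\Sob^1$ if $\nu\ge1$.
\item \emph{Robin.} Here $0<\nu<1$ and $\gamma_+u=\beta\gamma_-u$ for a real constant $\beta$. The form domain is $\Sob^1_\bullet=\Sob^1$. The Neumann condition is $\beta=0$.
\end{enumerate}
Terms containing $\beta$ are to be omitted in the Dirichlet case.

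For functions of $r$ alone, satisfying the boundary condition includes lying in $\Sob^1_\bullet$ near infinity. The following facts are standard \cite{Gan1,War1}. The form $|\gamma_-u|^2$ is infinitesimally bounded with respect to $\int r^4|\tw u|^2\,dr$. If $u,v$ satisfy the boundary condition and their images under $-\pa_r\Delta\pa_r+\mu r^2$ are square integrable near infinity, then
\begin{equation}\label{eq:wronskian}
\Delta\,(u'\bar v-u\bar v')\to0,\qquad r\to\infty.
\end{equation}
After a bounded real potential is added to this operator, the solutions of the homogeneous equation which satisfy the boundary condition are the multiples of one real function.

\subsection{Regular solutions}\label{subsect:regular}
\begin{defi}
A solution $\psi\in C^\infty(\mathcal M)$ of \eqref{eq:KG} is \emph{regular} if in each exterior it satisfies the boundary condition, and every $\Gamma\psi$ is a continuous function of $t$ with values in $\Sob^1_\bullet(r_++2)$.
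\end{defi}

Regular solutions form a Fr\'echet space, which is preserved by $\pa_t$ and $Q$. Cauchy data in $C_c^\infty(\Sigma)$ determine a unique regular solution: see \cite{Hol,Vas,War1} for well-posedness, and \cite[Theorem 1]{GW} for the propagation of tangential regularity. Likewise, the retarded and advanced solutions of $L\Psi=f$ have the same regularity as a regular solution if $f$ is smooth and compactly supported in an exterior.

The last statement remains true when $f$ is smooth, is supported in $\{|t|\le T,\ r\ge R\}$ for some $R>r_+$, and has all $\Gamma f$ in $L^2$. To see this, cut off $f$ at large $r$, commute, and pass to the limit using the energy estimate. The equation then gives smoothness in $r$.

The quadratic form of $L$ on $K_+$-invariant functions in the exterior is
\begin{multline*}
\mathfrak q(u)=\int_{r_+}^\infty\!\!\int_{\Sph}\Big(\Delta|\tw u|^2+\Delta_\theta|\pa_\theta u|^2+b\,|\pa_\phi u|^2+(V+\mu a^2\cos^2\theta)|u|^2\Big)\,d\sigma\,dr\\+\beta\int_{\Sph}|\gamma_-u|^2\,d\sigma,
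\end{multline*}
where
\[
b=\omega_+^2\left(\frac{(r_+^2+a^2\cos^2\theta)^2}{a^2\Delta_\theta\sin^2\theta}-\frac{(r^2-r_+^2)^2}{\Delta}\right).
\]
The identity
\begin{equation}\label{eq:Delta}
\Delta=(r^2-r_+^2)^2+\Delta'(r_+)(r-r_+)+(1+a^2+2r_+^2)(r-r_+)^2
\end{equation}
shows that $b\ge\omega_+^2(r_+^4/a^2-1)/\sin^2\theta>0$. This expresses the fact that $K_+$ is timelike in the exterior, up to the conformal boundary.

\begin{defi}
Let $\Par_+$ be the set of $(a,M)\in\Par$ for which the energy is positive, meaning that $\mathfrak q(u)\ge c\|u\|_{L^2}^2$ on $\Sob^1_\bullet(r_+)$ for some $c>0$.
\end{defi}

Some such hypothesis is needed, since a negative eigenvalue of $\mathfrak q$ produces growth in the exterior \cite{HW}. The next lemma is due to Holzegel--Warnick \cite{HW}, who also obtain positivity for the Neumann condition when the rotation is slow.

\begin{lem}\label{lem:positive}
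For the Dirichlet condition, $\Par_+=\Par$ for every $\nu>0$.
\end{lem}
\begin{proof}
A short proof is included in Appendix \ref{app:hardy}.
\end{proof}

\subsection{Decay of the energy}
The only information needed about late times is the following qualitative statement.

\begin{prop}\label{prop:decay}
Let $(a,M)\in\Par_+$, and let $r_0$ be sufficiently close to $r_+$. If $\psi$ is a regular solution, then in star coordinates
\[
\|\Gamma\psi(t^*)\|_{\Sob^1(r_0)}+\|\Gamma\psi(t^*,r_0)\|_{L^2(\Sph)}+\|\pa_r\Gamma\psi(t^*,r_0)\|_{L^2(\Sph)}\to0
\]
as $t^*\to+\infty$, for each tangential derivative $\Gamma$.
\end{prop}
\begin{proof}
(1) First consider $r\ge r_+$. Choose a spacelike slice on which $t^*$ is a smooth function of $r\in[r_+,\infty)$ vanishing for large $r$, and move it by the flow of $K_+$. The forward evolution is a strongly continuous semigroup on $\Sob^1_\bullet(r_+)\times L^2$. Three known results apply to it.
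\begin{itemize}\itemsep4pt
\item The semigroup is bounded when $\mathfrak q$ is positive. This is the theorem of Holzegel--Warnick \cite{HW}, the degeneracy of the $K_+$ energy at $r_+$ being removed by the red-shift estimate \cite{DR}.
\item Any point of the imaginary axis in the spectrum of its generator is an eigenvalue, and the eigenfunctions are smooth up to $r=r_+$. This is part of Warnick's theorem on the discreteness of quasinormal frequencies \cite{War2}; see also \cite{Gan2}.
\item A bounded semigroup whose generator has no imaginary spectrum converges strongly to zero \cite{AB,LV}.
\end{itemize}

It remains to exclude a mode satisfying $K_+\psi=-i\lambda\psi$ with $\lambda$ real. If $\lambda=0$, then pairing the equation with the mode gives $\mathfrak q(\psi)=0$, so $\psi=0$. If $\lambda\ne0$, separate variables, and consider a component $e^{-i\omega t^*+im\phi^*}S(\theta)u(r)$ with $\omega=\lambda+\omega_+m$. Let $w$ be its radial part in Boyer--Lindquist coordinates. The quantity $\Im(\Delta w'\bar w)$ is constant, vanishes by \eqref{eq:wronskian}, and tends to $-(r_+^2+a^2)\lambda|u(r_+)|^2$ at the horizon. Thus $u(r_+)=0$. The indicial roots of the equation for $u$ at $r_+$ are zero and a nonzero imaginary number, so $u=0$.

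The energy of every regular solution in $r\ge r_+$ therefore tends to zero. By commuting and the trace theorem, so do all tangential derivatives of $\psi$ on the event horizon.

(2) Near $r=r_+$ the function $t^*-r$ is a time function. By \cite[Theorem 7.1]{DR} there is a $K_+$-invariant timelike vector field near the horizon whose deformation tensor, contracted with the massless stress-energy tensor of $\psi$, is bounded below by $c|d\psi|^2$. Let $e(T)$ be the associated energy on $\{t^*-r=T,\ r_0\le r\le r_+\}$. The divergence theorem gives
\[
e'(T)+c\,e(T)+c\int_{r=r_0}|d\psi|^2\,d\sigma\le C\int_{r=r_+}\big(|\psi|^2+|\pa_t\psi|^2+|\nabla_{\Sph}\psi|^2\big)\,d\sigma,
\]
where the integrals are over the two boundary spheres. The mass term has been absorbed by the Poincar\'e inequality in $r$, which is possible when $r_+-r_0$ is small. The right side tends to zero by (1). Hence so do $e(T)$ and the flux through $r=r_0$ over unit time intervals. Commuting completes the proof.
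\end{proof}

\section{Stationary states}\label{sect:states}

This section studies solutions of $L\psi=0$ which are invariant under $K_-$.

\subsection{Separation of variables}
On $K_-$-invariant functions, $Q$ acts as
\begin{equation}\label{eq:A}
A=-\frac1{\sin\theta}\pa_\theta\,\Delta_\theta\sin\theta\,\pa_\theta-\frac{\Xi^2}{\Delta_\theta\sin^2\theta}\left(\frac{r_-^2+a^2\cos^2\theta}{r_-^2+a^2}\right)^2\pa_\phi^2+\mu a^2\cos^2\theta.
\end{equation}
This is a self-adjoint elliptic operator on $\Sph$. Choose an orthonormal basis $Y_j$, $j\ge1$, with
\[
AY_j=\Lambda_jY_j,\qquad \pa_\phi Y_j=im_jY_j,\qquad \Lambda_1\le\Lambda_2\le\cdots.
\]
By ellipticity and Weyl's law, $\Lambda_j+C$ is comparable to $j$ for $C$ large, $m_j^2\le Cj$, and $\sup|Y_j|$ grows polynomially. The coefficients of a smooth function in this basis are $\mathcal O(j^{-\infty})$, that is, $\mathcal O(j^{-k})$ for every $k$. When the parameters vary, $j$ is replaced by the pair $(m,\ell)$, where $\Lambda_{m0}<\Lambda_{m1}<\cdots$ are the eigenvalues with azimuthal number $m$.

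The function $w(r)Y_j(\theta,\phi-\omega_-t)$ solves \eqref{eq:KG} if and only if $\mathcal R_jw=0$, where
\[
\mathcal R_j=-\pa_r\Delta\pa_r+\mu r^2+\Lambda_j-\frac{H^2}{\Delta},\qquad H=m_j\omega_-(r^2-r_-^2).
\]
Equivalently,
\begin{equation}\label{eq:radial}
(\Delta\pa_r)^2w+\Omega w=0,\qquad \Omega=H^2-\Delta\,(\Lambda_j+\mu r^2).
\end{equation}
The indicial roots at $r_+$ are $\pm iH(r_+)/\Delta'(r_+)$. They are distinct if $m_j\ne0$, and then all solutions are bounded near $r_+$. If $m_j=0$, solutions grow at most logarithmically.

\subsection{States in the exterior}
Let $w_j$ be the real solution of \eqref{eq:radial} on $(r_+,\infty)$ which satisfies the boundary condition and
\begin{equation}\label{eq:normalization}
\lim_{r\to r_+}\big((\Delta w_j')^2+H^2w_j^2\big)=1.
\end{equation}
It is unique up to sign. The normalization is always possible if $m_j\ne0$. If $m_j=0$, it is possible on $\Par_+$: otherwise there would be a nonzero solution $w$ which is smooth at $r_+$ and has $\mathfrak q(wY_j)=0$.

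\begin{defi}\label{defi:dio}
The parameters $(a,M)\in\Par_+$ are \emph{Diophantine} if there exist $C,N$ such that $\|w_j\|_{L^2(r_+,\infty)}\le Cj^N$ for all $j$.
\end{defi}

The name is explained by the next lemma. Given $R>r_+$, realize $\mathcal R_j$ on $L^2(R,\infty)$ with the condition $w(R)=0$ and the boundary condition at infinity. This operator is self-adjoint, and has discrete spectrum $e_{j0}<e_{j1}<\cdots$.

\begin{lem}\label{lem:exterior}
For $C_0$ sufficiently large there exist $r_1>r_+$ and $C>0$ with the following properties.
\begin{enumerate}\itemsep6pt
\item If $\Lambda_j\ge C_0(1+m_j^2)$, then $\|w_j\|_{L^2}\le C$.
\item If $\Lambda_j\le C_0(1+m_j^2)$ and $m_j\ne0$, then on $(r_+,r_1]$,
\[
\Omega\ge m_j^2/C,\qquad 1/C\le(\Delta w_j')^2+\Omega w_j^2\le C.
\]
Furthermore, for each $R\in(r_+,r_1)$,
\begin{equation}\label{eq:divisor}
\|w_j\|_{L^2}\le C_R\Big(1+\max_n|e_{jn}|^{-1}\Big).
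\end{equation}
\end{enumerate}
The numbers $C_0$, $C$, and $r_1-r_+$ can be chosen locally uniformly in $(a,M)$.
\end{lem}
\begin{proof}
Drop the index $j$, and let $E=(\Delta w')^2+\Omega w^2$. Then $E'=\Omega'w^2$, and $E\to1$ at $r_+$.

(1) Since $\Delta'>0$ on $[r_+,\infty)$, for $C_0$ large one has $\Omega'\le-c\Lambda$ and $|\Omega|\le C\Lambda$ on $[r_+,r_++3]$. On this interval,
\[
c\Lambda\int_{r_+}^rw^2\le1-E(r)\le1+C\Lambda\,w(r)^2.
\]
Averaging over $r\in[r_++2,r_++3]$ gives
\begin{equation}\label{eq:near}
c\Lambda\int_{r_+}^{r_++2}w^2\le1+C\Lambda\int_{r_++2}^\infty w^2.
\end{equation}
Let $\chi$ vanish for $r\le r_++1$ and equal one for $r\ge r_++2$. Pairing $\mathcal Rw=0$ with $\chi^2w$ shows that the quadratic form of $\mathcal R$ at $\chi w$ equals $\int\Delta(\chi')^2w^2$. This form is at least $(\Lambda-C(1+m^2))\|\chi w\|^2$. Hence
\[
\Lambda\int_{r_++2}^\infty w^2\le C\int_{r_+}^{r_++2}w^2.
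\]
Insert this into \eqref{eq:near} and absorb the last term, using that $\Lambda\ge C_0$ is large.

(2) Here $H(r_+)^2\ge cm^2$, and $|\Omega'|\le Cm^2$ near $r_+$. Thus $\Omega\ge cm^2/2$ on an interval $[r_+,r_1]$ independent of $j$. On that interval $|E'|\le CE$, which gives the bounds on $E$. Now let $\chi$ vanish near $[r_+,R]$ and equal one for $r\ge r_1$. Then $\chi w$ lies in the domain of the self-adjoint realization, and
\[
\mathcal R(\chi w)=-2\chi'\Delta w'-(\Delta\chi')'w
\]
is bounded in $L^2$ independently of $j$. The spectral theorem gives \eqref{eq:divisor}.
\end{proof}

\subsection{States in the interior}\label{subsect:glue}
On $(r_-,r_+)$, equation \eqref{eq:radial} reads $\pa_s^2\xi+\Omega\xi=0$ for $s\in\RR$. Since $H(r_-)=0$, there is a unique solution $\xi_j$ which tends to one as $s\to+\infty$, and it is real.

To join $\xi_j$ to $w_j$, pass to star coordinates. By \eqref{eq:Lstar}, the operator $L$ acts on $u(r)Y_j(\theta,\phi^*-\omega_-t^*)$ through the operator $P_j=e^{i\vartheta}\mathcal R_je^{-i\vartheta}$, where
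\[
\vartheta=\int_{r_0}^r\frac H\Delta\,dr\quad(r<r_+),\qquad \vartheta=-\int_r^\infty\frac{\zeta H}\Delta\,dr\quad(r>r_+).
\]
The coefficients of $P_j$ are smooth across $r_+$, and near that point
\[
P_ju=-(\Delta u'-2iHu)'+(\Lambda_j+\mu r^2-iH')u.
\]
If $u=e^{i\vartheta}w$ is a solution on either side, it follows that
\begin{equation}\label{eq:matching}
\Delta u'-2iHu=e^{i\vartheta}(\Delta w'-iHw)
\end{equation}
has a limit at $r_+$. For $w=w_j$ the limit has modulus one by \eqref{eq:normalization}. There is therefore a unique $c_j\in\mathbb C$ such that \eqref{eq:matching} is continuous across $r_+$ for the function
\[
u_j=\begin{cases}e^{i\vartheta}\xi_j&\text{if }r<r_+,\\ c_j\,e^{i\vartheta}w_j&\text{if }r>r_+.\end{cases}
\]
Note that $|c_j|^2$ is the limit of $(\pa_s\xi_j)^2+H^2\xi_j^2$ as $s\to-\infty$.

\begin{lem}\label{lem:interior}
Let $(a,M)\in\Par_+$. There exist $C,N$ such that the following hold.
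\begin{enumerate}\itemsep6pt
\item $|\xi_j-1|+|\pa_s\xi_j|\le Cj^Ne^{-\kappa s}$ for $s\ge0$.
\item $\|u_j\|_{L^2(r_0,\infty)}\le Cj^N(1+\|w_j\|_{L^2})$.
\item If $m_j\ne0$, then $|c_j|\ge j^{-N}/C$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $S=C_1\log(2j)$, where $C_1$ is large. Since $|\Omega|\le Cje^{-\kappa s}$ for $s\ge0$, the Volterra equation
\[
\xi_j(s)=1-\int_s^\infty(s'-s)\,\Omega(s')\,\xi_j(s')\,ds'
\]
gives $|\xi_j-1|+|\pa_s\xi_j|\le Cje^{-\kappa s}\le1/2$ for $s\ge S$.

Next let $\widetilde\Omega=H^2+|\Delta|(\Lambda_j+C_2)$, with $C_2$ chosen so that $\Lambda_j+C_2$ is comparable to $j$. Because $|\pa_sH|\le C|m_j\Delta|$ and $m_j^2\le Cj$, one has $|\pa_s\widetilde\Omega|\le C\widetilde\Omega$ on $\RR$. Also $|\Omega-\widetilde\Omega|\le C|\Delta|$. Consequently
\[
E=(\pa_s\xi_j)^2+\widetilde\Omega\,\xi_j^2\quad\text{satisfies}\quad|\pa_sE|\le CE,
\]
with $C$ independent of $j$. At $s=S$, and hence on all of $[-S,S]$, the function $E$ is bounded above and below by powers of $2j$. The same is true of $|\Delta|$ on this interval. This proves (1), and bounds $\xi_j$ and $\pa_s\xi_j$ polynomially on $[-S,S]$.

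Finally, for $s\le-S$ one has $|\Omega-H(r_+)^2|\le Cje^{-\Delta'(r_+)|s|}$. For $C_1$ large, the integral of this bound against $1+|s|$ is bounded independently of $j$. If $m_j\ne0$, then $|H(r_+)|\ge c$. By Gr\"onwall's inequality, $(\pa_s\xi_j)^2+H(r_+)^2\xi_j^2$ stays comparable to $E(-S)$, which proves (3). If $m_j=0$, Gr\"onwall's inequality bounds $|\pa_s\xi_j|+|\xi_j|/(1+|s|)$ polynomially. In both cases $|c_j|$ and $\|\xi_j\|_{L^2(r_0,r_+)}$ grow polynomially, which proves (2).
\end{proof}

\section{Dependence on the black hole mass}\label{sect:mass}

\subsection{Monotonicity}
Let $\mathcal K\subset\Par$ be a compact rectangle, and suppose that $R>r_+$ on $\mathcal K$. Write $e_{m\ell n}(a,M)$ for the eigenvalues of $\mathcal R_{m\ell}$ on $(R,\infty)$.

\begin{lem}\label{lem:monotone}
There exist $c,C>0$ such that the following hold on $\mathcal K$, for all $m\ne0$ and $\ell,n\ge0$.
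\begin{enumerate}\itemsep6pt
\item If $M'>M$, then $e_{m\ell n}(a,M')\le e_{m\ell n}(a,M)-cm^2(M'-M)$.
\item $e_{m\ell n}+Cm^2\ge c(m^2+\ell^2+n^2)$.
\item The functions $\log(e_{m\ell n}+Cm^2)$ and $\log(\Lambda_{m\ell}+Cm^2)$ are Lipschitz in $(a,M)$, uniformly in $m,\ell,n$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $e_{m\ell n}=\Lambda_{m\ell}+\lambda_{mn}$, where $\lambda_{mn}$ are the eigenvalues of the form
\[
\mathfrak r_m(w)=\int_R^\infty\Big(\Delta|\tw w|^2+V|w|^2-\frac{H^2}\Delta|w|^2\Big)dr+\beta|\gamma_-w|^2,\qquad w(R)=0.
\]
The form domains of $A$ and $\mathfrak r_m$ do not depend on $(a,M)$. By the min-max principle, it suffices to compare the forms.

(1) By \eqref{eq:roots}, the number $k=(r_-^2+a^2)^{-1}$ satisfies $\pa_Mk>0$. The mass enters \eqref{eq:A} only through the square of the positive factor $1-ka^2\sin^2\theta$. Hence $\Lambda_{m\ell}$ is nonincreasing in $M$.

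For the radial form, $\pa_M\Delta=-2r$ and $\pa_MV=2(\nu-3/2)^2/r$, so
\[
\pa_M\big(\Delta|\tw w|^2+V|w|^2\big)=-2r|w'|^2+(2\nu-3)(|w|^2)'.
\]
The last term integrates to zero, since $w$ vanishes at $R$ and at infinity. Furthermore
\[
|H|=|m|\,a\Xi\,\big(k(r^2+a^2)-1\big)
\]
increases with $M$, while $\Delta$ decreases. Therefore
\[
\pa_M\frac{H^2}\Delta\ge2m^2a^2\Xi^2\,k\,(\pa_Mk)\,\frac{(r^2-r_-^2)(r^2+a^2)}\Delta\ge cm^2,
\]
uniformly for $r\ge R$. Altogether $\pa_M\mathfrak r_m(w)\le-cm^2\|w\|^2$.

(2) After adding a large multiple of $m^2$, the angular and radial forms are uniformly comparable to
\[
\int_{\Sph}|\nabla_{\Sph}Y|^2\,d\sigma\qquad\text{and}\qquad\int_R^\infty\big(r^4|\tw w|^2+m^2|w|^2\big)\,dr,
\]
where $Y$ has azimuthal number $m$. The first of these has eigenvalues $(|m|+\ell)(|m|+\ell+1)$. In the variable $x=1/r$, the second is the form of the Bessel operator $D_x^2+(\nu^2-1/4)x^{-2}+m^2$ on $(0,1/R)$. Its eigenvalues are $m^2+R^2z_n^2$, where $z_n$ are the positive zeros of the Bessel function of order $\nu$ in the Dirichlet case, and of order $-\nu$ in the Robin case. These satisfy $z_n\ge cn$.

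(3) The derivatives of the two forms with respect to $(a,M)$ are bounded by constant multiples of the comparison forms in (2).
\end{proof}

\subsection{Hausdorff dimension}

\begin{theo}\label{theo:dimension}
The set of non-Diophantine parameters in $\Par_+$ has Hausdorff dimension at most one. Its intersection with each line $a=\mathrm{const}$ has Hausdorff dimension zero.
\end{theo}
\begin{proof}
Suppose that $(a,M)$ is not Diophantine. Then $\|w_j\|$ grows faster than every power of $j$ along a subsequence. By Lemma \ref{lem:exterior}(1), along this subsequence $j$ is eventually comparable to $m_j^2$. Choose a rational $R\in(r_+,r_1)$, and a rectangle $\mathcal K\ni(a,M)$ with rational vertices on which $r_+<R$. By \eqref{eq:divisor}, for every $N$ the point $(a,M)$ lies in infinitely many of the sets
\[
Z_m^N=\bigcup_{\ell,n}Z^N_{m\ell n},\qquad Z^N_{m\ell n}=\{(a,M)\in\mathcal K:|e_{m\ell n}|\le|m|^{-N}\}.
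\]
There are countably many pairs $(\mathcal K,R)$. It therefore suffices to fix one, and to estimate the dimension of $\limsup_mZ_m^N$ for large $N$.

By Lemma \ref{lem:monotone}(2), for each $m$ only $\mathcal O(m^2)$ of the sets $Z^N_{m\ell n}$ are nonempty. By Lemma \ref{lem:monotone}(1), each of them meets a line $a=\mathrm{const}$ in an interval of length $\mathcal O(|m|^{-N})$. Since $\sum m^2|m|^{-Nd}$ converges for $d>3/N$, the intersection of $\limsup_mZ_m^N$ with this line has dimension at most $3/N$.

Now divide $\mathcal K$ into $\mathcal O(|m|^N)$ strips $|a-a_0|\le|m|^{-N}$. If $(a,M)\in Z^N_{m\ell n}$ lies in such a strip, then $|e_{m\ell n}(a_0,M)|\le Cm^2|m|^{-N}$ by Lemma \ref{lem:monotone}(3). By monotonicity, this confines $M$ to an interval of length $\mathcal O(|m|^{-N})$. Thus $Z_m^N$ is covered by $\mathcal O(|m|^{N+2})$ squares of side $|m|^{-N}$, and $\limsup_mZ_m^N$ has dimension at most $1+3/N$. Let $N\to\infty$.
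\end{proof}

\subsection{Baire category}
The same monotonicity produces masses for which the $w_j$ are exponentially large.

\begin{prop}\label{prop:baire}
Fix $0<a<1$. For a residual set of $M$ with $(a,M)\in\Par$, there exist a nondegenerate compact interval $I\subset(r_+,\infty)$ and $c>0$ such that $\min_I|w_j|\ge e^{c\sqrt j}$ for infinitely many $j$ with $m_j\ne0$.
\end{prop}
\begin{proof}
It suffices to show that each mass $M_*$ has a neighborhood in which this set is residual. For $m>0$ write $\omega=\omega_-m$, so that
\[
\Omega=\omega^2\Delta\Big(F-\frac{\Lambda_{m\ell}}{\omega^2}\Big)-\mu r^2\Delta,\qquad F=\frac{(r^2-r_-^2)^2}\Delta.
\]

(1) The first step is to locate a potential barrier. The function $F$ tends to $+\infty$ at $r_+$, and
\[
F=1-(1+a^2+2r_-^2)r^{-2}+\mathcal O(r^{-3}),\qquad r\to\infty.
\]
Also $r_-^4<a^2$ by \eqref{eq:roots}. At $M=M_*$, choose a regular value $z$ of $F$ with
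\[
\max\{\inf F,\ r_-^4/a^2\}<z<1.
\]
Let $r_z$ be the smallest solution of $F=z$ in $r>r_+$. Choose $r_z<R_1<R_2<R_3$ such that $F<z$ on $(r_z,R_3]$, and set $I=[R_2,R_3]$.

Given $\varepsilon>0$, take $R\in(r_z,R_1)$ sufficiently close to $r_z$. Then there are an open interval $\mathcal I\ni M_*$ and $\eta>0$ such that
\begin{equation}\label{eq:barrier}
\Omega\ge-\varepsilon^2m^2\ \text{ on }(r_+,R],\qquad \Omega\le0\ \text{ on }[R,R_3],\qquad \Omega\le-cm^2\ \text{ on }[R_1,R_3]
\end{equation}
whenever $M\in\mathcal I$, $|\Lambda_{m\ell}/\omega^2-z|<\eta$, and $m$ is large. Here $c$ does not depend on $\varepsilon$. After shrinking $\mathcal I$, the inequalities $r_+<R$, $F(R_3)<z$, and $r_-^4/a^2<z$ also hold on $\mathcal I$.

(2) In this situation, suppose that $w=w_{m\ell}$ vanishes at $R$. Let $r_1$ be as in Lemma \ref{lem:exterior}, with $C_0$ so large that its second part applies. On $[r_1,R]$ the function
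\[
E=(\Delta w')^2+(\Omega+2\varepsilon^2m^2)w^2
\]
satisfies
\[
|E'|=|\Omega'w^2+4\varepsilon^2m^2ww'|\le C(\varepsilon^{-2}+\varepsilon m)E,
\]
with $C$ independent of $\varepsilon$. Since $E(r_1)\ge1/C$, it follows that $|\Delta w'(R)|\ge c_\varepsilon e^{-C\varepsilon m}$.

By \eqref{eq:barrier}, on $[R,R_3]$ the function $|w|$ is increasing and convex in the variable $\int dr/\Delta$. Comparison with a hyperbolic sine on $[R_1,R_3]$ gives $|w|\ge e^{2c_1m}|\Delta w'(R)|$ on $I$ for large $m$, where $c_1>0$ does not depend on $\varepsilon$. Fix $\varepsilon$ with $C\varepsilon<c_1$. Then for large $m$,
\begin{equation}\label{eq:large}
\min_I|w_{m\ell}|>e^{c_1m}.
\end{equation}

(3) Let $\mathcal U_k$ be the set of $M\in\mathcal I$ such that \eqref{eq:large} holds for some $m\ge k$ and some $\ell$. This set is open, since $|w_{m\ell}|$ depends continuously on $M$. To see that it is dense, fix $M'\in\mathcal I$.

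The part of the potential in \eqref{eq:A} which is quadratic in $m$ equals
\[
\omega^2\,\frac{(r_-^2+a^2\cos^2\theta)^2}{a^2\Delta_\theta\sin^2\theta},
\]
and it takes the value $z\omega^2$ at some $\theta\in(0,\pi/2)$. Testing on a bump function of width $m^{-1/2}$ centered there shows that $\Lambda_{m\ell}=z\omega^2+\mathcal O(m^{3/2})$ for some $\ell$. Similarly $F=z$ at some point $r>R_3$, so $\lambda_{mn}=-z\omega^2+\mathcal O(m^{3/2})$ for some $n$.

Thus $e_{m\ell n}(a,M')=\mathcal O(m^{3/2})$. By Lemma \ref{lem:monotone}, this eigenvalue vanishes at a mass $M''=M'+\mathcal O(m^{-1/2})$, at which $\Lambda_{m\ell}/\omega^2=z+\mathcal O(m^{-1/2})$. Its vanishing means that $w_{m\ell}(R)=0$. By (2), $M''\in\mathcal U_k$ for large $m$.

Hence $\bigcap_k\mathcal U_k$ is residual in $\mathcal I$. For $M$ in this intersection, \eqref{eq:large} holds for arbitrarily large $m$, and the corresponding indices satisfy $j\le Cm^2$ by Lemma \ref{lem:exterior}(1).
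\end{proof}

\section{Propagation to the Cauchy horizon}\label{sect:interior}

Throughout this section $(a,M)\in\Par_+$ is arbitrary, and $\psi$ is a regular solution. Constants may depend on $\psi$.

\subsection{A rough bound}
In the coordinates $(\tau,s,\theta,\phi_-)$ on $\mathcal B$, the equation is
\begin{equation}\label{eq:interior}
\pa_s^2\psi=W^2\psi-|\Delta|(Q+\mu r^2)\psi,\qquad W=\pa_\tau+(r^2-r_-^2)\pa_t.
\end{equation}
Here $\pa_t$ still denotes the Killing field of Section \ref{subsect:metric}. It is a constant combination of $\pa_\tau$ and $\pa_{\phi_-}$.

\begin{lem}\label{lem:rough}
For each $\Gamma$, one has $|\Gamma\psi|+|\Gamma\pa_s\psi|\le C(1+s)^2$ on $s\ge0$. For fixed $s$, the left side tends to zero as $|\tau|\to\infty$, uniformly on $\Sph$.
\end{lem}
\begin{proof}
First consider a solution $v$ of \eqref{eq:interior} with compactly supported data at $s=0$. Let $\widetilde Q=Q+|\mu|+1\ge1$, and set
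\[
E(s)=\|\pa_sv\|^2+\|Wv\|^2+|\Delta|\langle\widetilde Qv,v\rangle,
\]
with norms in $L^2(\RR\times\Sph)$. Then
\[
\pa_sE=4r\Delta\Re\langle Wv,\pa_tv\rangle+\Delta'|\Delta|\langle\widetilde Qv,v\rangle+\mathcal O(|\Delta|)\,\|v\|\,\|\pa_sv\|.
\]
The identity $\rho^2\pa_t=W-a(a\sin^2\theta\,\pa_t+\Xi\pa_\phi)$ shows that $|\Delta|\,\|\pa_tv\|^2\le CE$. Since $\Delta'<0$ near $r_-$, it follows that $\pa_sE\le C|\Delta|^{1/2}E$. The coefficient is integrable in $s$, so $E(s)\le CE(0)$. Thus $\|\pa_sv\|$ is bounded, and $\|v\|$ grows at most linearly. After commuting, the same holds for all tangential derivatives.

By Proposition \ref{prop:decay} and its counterpart on the left, the Cauchy data of $\psi$ at $s=0$ tend to zero with all derivatives as $|\tau|\to\infty$. The coefficients of \eqref{eq:interior} are bounded, so the speed of propagation is bounded. Hence $\psi$ near $(\tau,s)$ depends only on the data in an interval of length $C(1+s)$ around $\tau$. Cut off the data outside such an interval, and apply the preceding estimates together with Sobolev embedding.
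\end{proof}

\subsection{A d'Alembert formula}
Define the angular components of $\psi$, and their fluxes through $r=r_0$, by
\[
p_j(\tau,s)=\langle\psi(\tau,s,\cdot),Y_j\rangle_{L^2(\Sph)},\qquad J_j(\tau)=\big(\xi_j\,\pa_sp_j-p_j\,\pa_s\xi_j\big)\big|_{s=0}.
\]
By Lemmas \ref{lem:interior} and \ref{lem:rough}, $\sup|J_j|=\mathcal O(j^{-\infty})$.

\begin{lem}\label{lem:dalembert}
On $s\ge0$,
\[
2p_j(\tau,s)=\int_{\tau-s}^{\tau+s}J_j(\tau')\,d\tau'+B_j(\tau,s),
\]
where $B_j$ extends continuously to the Cauchy horizon and $\sup|B_j|=\mathcal O(j^{-\infty})$.
\end{lem}
\begin{proof}
Collect the terms on the right side of \eqref{eq:interior} which contain $\pa_\tau$, and write their sum as $\pa_\tau D\psi$. Then $D-\pa_\tau$ is a first order operator on $\RR\times\Sph$ whose coefficients are $\mathcal O(e^{-\kappa s})$ with all angular derivatives. Projecting onto $Y_j$ gives
\[
\pa_s^2p_j+\Omega p_j=\pa_\tau\langle D\psi,Y_j\rangle.
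\]
Since $\xi_j$ solves the homogeneous equation, this implies the conservation law
\[
\pa_sX=\pa_\tau X',\qquad X=\xi_j\,\pa_sp_j-p_j\,\pa_s\xi_j,\quad X'=\xi_j\langle D\psi,Y_j\rangle.
\]
Integrate over the triangle with vertices $(\tau\pm s,0)$ and $(\tau,s)$ to obtain
\[
\int_{\tau-s}^{\tau+s}J_j\,d\tau'=\sum_\pm\int_0^s(X\mp X')\big(\tau\pm(s-s'),s'\big)\,ds'.
\]
Write $X\mp X'=(\pa_s\mp\pa_\tau)p_j+\epsilon_\pm$. The first term is the derivative of $p_j$ along the corresponding side of the triangle. The formula therefore holds with
\[
B_j=\sum_\pm\Big(p_j(\tau\pm s,0)-\int_0^s\epsilon_\pm(\tau\pm s\mp s',s')\,ds'\Big).
\]

By Lemma \ref{lem:interior}(1) and Lemma \ref{lem:rough}, $|\epsilon_\pm|\le C_kj^{-k}e^{-\kappa s/2}$ for every $k$. This gives the bound on $B_j$. Moreover $\epsilon_\pm$ and $p_j$ tend to zero as $|\tau|\to\infty$ with $s$ fixed. By dominated convergence, each summand in $B_j$ extends to a continuous function of $(\tau\pm s,s)\in[-\infty,\infty]\times[0,\infty]$. These variables are continuous functions of $(U_+,U_-)$ up to the Cauchy horizon.
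\end{proof}

\subsection{The flux through $r=r_0$}
The function $J_j$ may decay very slowly. Its primitive, however, can be computed by continuing the conservation law to the conformal boundary.

Use the coordinates $(t^*,r,\theta,\phi^*-\omega_-t^*)$ on $r\ge r_0$, in which $K_-=\pa_{t^*}$. By \eqref{eq:Lstar},
\[
L=L_0+\pa_{t^*}L_1,
\]
where $L_0$ acts as $P_j$ on the $j$th angular component. The first order operator $L_1$ is a combination of $1$, $\pa_{t^*}$, $\pa_\phi$, and $\zeta\pa_r$. Its coefficients are bounded, along with all their angular derivatives.

\begin{lem}\label{lem:flux}
Let $\Psi$ be a regular solution, or a retarded solution of $L\Psi=f$ as in Section \ref{subsect:regular}; in the first case $f=0$. Define $J_j$ using $\Psi$, and let
\[
G_j(t^*)=(r_0^2+a^2)\,\xi_j(r_0)\,\langle\Psi,Y_j\rangle|_{r=r_0}-\int_{r_0}^\infty\langle L_1\Psi,Y_j\rangle\,\bar u_j\,dr.
\]
Then, with $t^*=(r_-^2+a^2)\tau$,
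\begin{equation}\label{eq:flux}
J_j=\pa_{t^*}G_j+\int_{r_0}^\infty\langle f,Y_j\rangle\,\bar u_j\,dr.
\end{equation}
\end{lem}
\begin{proof}
Let $p=\langle\Psi,Y_j\rangle$, now as a function of $(t^*,r)$. It satisfies
\begin{equation}\label{eq:projected}
P_jp=\langle f,Y_j\rangle-\pa_{t^*}\langle L_1\Psi,Y_j\rangle.
\end{equation}
Away from $r_+$ one has $(P_jp)\bar u_j=-\pa_r\mathcal W$, where
\[
\mathcal W=(\Delta\pa_rp-i\zeta Hp)\,\bar u_j-p\,\overline{(\Delta u_j'-i\zeta Hu_j)}.
\]
Near $r_+$ this equals
\[
\Delta\bar u_j\,\pa_rp-p\,\overline{(\Delta u_j'-2iHu_j)}.
\]
The function $p$ is smooth, $\Delta u_j\to0$ at $r_+$, and \eqref{eq:matching} is continuous by the choice of $c_j$. Hence $\mathcal W$ is continuous across $r_+$. It vanishes at infinity by \eqref{eq:wronskian}. Therefore
\[
\int_{r_0}^\infty(P_jp)\,\bar u_j\,dr=\mathcal W(r_0)=\big(\xi_j(\Delta\pa_rp-iHp)-p\,\pa_s\xi_j\big)\big|_{r=r_0}.
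\]
In star coordinates the vector field $\pa_s$ is $\Delta\pa_r+W$, and
\[
\langle W\Psi,Y_j\rangle=(r^2+a^2)\pa_{t^*}p-iHp.
\]
Thus $J_j=\mathcal W(r_0)+(r_0^2+a^2)\,\xi_j(r_0)\,\pa_{t^*}p|_{r=r_0}$. Now use \eqref{eq:projected}.
\end{proof}

\begin{prop}\label{prop:components}
For a regular solution $\psi$, the improper integrals
\[
I_j^+=\int_0^\infty J_j\,d\tau,\qquad I_j^-=\int_{-\infty}^0J_j\,d\tau
\]
converge, and are continuous linear functionals of $\psi$. Each $p_j$ extends continuously to the Cauchy horizon, and for every $k$,
\begin{equation}\label{eq:key}
\sup_{\tau\in\RR,\ s\ge0}|p_j|\le C_k\,j^{-k}\big(1+\|w_j\|_{L^2}\big).
\end{equation}
At a fixed point $(U_+,U_-)$ of the Cauchy horizon,
\begin{equation}\label{eq:values}
2p_j=\mathcal O(j^{-\infty})+\begin{cases}I_j^+&\text{if }U_+=0,\ U_-<0,\\ I_j^-&\text{if }U_-=0,\ U_+<0,\\ I_j^++I_j^-&\text{if }U_+=U_-=0.\end{cases}
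\end{equation}
\end{prop}
\begin{proof}
By Proposition \ref{prop:decay}, for each $k$ the norms of $A^kL_1\psi$ in $L^2((r_0,\infty)\times\Sph)$ and of $A^k\psi|_{r=r_0}$ in $L^2(\Sph)$ are bounded on $t^*\ge0$, and tend to zero. Lemma \ref{lem:interior} and the Cauchy--Schwarz inequality then give
\[
\sup_{t^*\ge0}|G_j|\le C_k\,j^{-k}\big(1+\|w_j\|_{L^2}\big),\qquad \lim_{t^*\to\infty}G_j=0.
\]
By \eqref{eq:flux} with $f=0$, the primitive $\int_0^\tau J_j$ satisfies the same bound on $\tau\ge0$. It converges to
\[
I_j^+=-G_j(0)/(r_-^2+a^2),
\]
which depends continuously on $\psi$.

The isometry exchanging the exteriors replaces $m_j$ by $-m_j$, and leaves $\Lambda_j$, $\xi_j$, and $|w_j|$ unchanged. It gives the same conclusions on $\tau\le0$. All the assertions now follow from Lemma \ref{lem:dalembert}.
\end{proof}

\section{Boundedness and blow-up}\label{sect:main}

\subsection{The alternative}
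A solution is said to \emph{blow up} if $\|\psi(U_+,U_-,\cdot)\|_{L^2(\Sph)}\to\infty$ as $(U_+,U_-)$ approaches any point of the Cauchy horizon from within $\mathcal B$.

\begin{theo}\label{theo:alternative}
Let $(a,M)\in\Par_+$.
\begin{enumerate}\itemsep6pt
\item If $(a,M)$ is Diophantine, then every regular solution is bounded in $\mathcal B$ and extends continuously to the whole Cauchy horizon, including its bifurcation sphere.
\item If $(a,M)$ is not Diophantine, then the solutions which blow up form a residual subset of the space of regular solutions.
\end{enumerate}
\end{theo}
\begin{proof}
(1) By \eqref{eq:key}, $\sup|p_j|=\mathcal O(j^{-\infty})$. The series $\psi=\sum p_jY_j$ therefore converges uniformly on $r_-<r\le r_0$, and each of its terms is continuous up to the Cauchy horizon.

On $\{r_0\le r\le r_+,\ t^*\ge0\}$, boundedness follows from Proposition \ref{prop:decay} and Sobolev embedding. The same is true of the corresponding region on the left. The rest of $\mathcal B$ has compact closure in $\mathcal M$.

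(2) Consider the three sets of regular solutions on which, respectively,
\begin{equation}\label{eq:unbounded}
\sup_j|I_j^+|=\infty,\qquad \sup_j|I_j^-|=\infty,\qquad \sup_j|I_j^++I_j^-|=\infty.
\end{equation}
A solution in their intersection blows up. Indeed $\|\psi\|_{L^2(\Sph)}\ge|p_j|$ and each $p_j$ is continuous. The lower limit of the norm at a point of the Cauchy horizon is thus at least the supremum of $|p_j|$ at that point, which is infinite by \eqref{eq:values}.

Each of the three sets is a $G_\delta$ whose complement is a linear subspace, so it is dense as soon as it is nonempty. By symmetry, it suffices to find one solution for which the first and third conditions in \eqref{eq:unbounded} hold.

Choose indices $j_k$ along which $\|w_{j_k}\|$ grows faster than every power of $j_k$. After discarding finitely many, they fall under part (2) of Lemma \ref{lem:exterior}. In particular $m_{j_k}\ne0$, and the norms of $w_{j_k}$ in $L^2(r_+,r_1)$ are bounded. Hence there are cutoffs $0\le\chi_k\le1$, compactly supported in $r>(r_++r_1)/2$ and with uniformly bounded derivatives of each order, such that
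\[
N_k:=\|\chi_kw_{j_k}\|\ge\tfrac12\|w_{j_k}\|.
\]
Set $g_k=\chi_k^2w_{j_k}/N_k$. Then
\begin{equation}\label{eq:gk}
\|g_k\|_{L^2}\le1,\qquad \int g_kw_{j_k}\,dr=N_k.
\end{equation}
By \eqref{eq:radial}, each derivative of $g_k$ is bounded on compact sets by a power of $j_k$.

Take $\chi\in C_c^\infty((-\infty,0))$ with integral one, and in the right exterior define
\begin{equation}\label{eq:source}
f=\chi(t)\sum_kN_k^{-1/2}g_k(r)\,Y_{j_k}(\theta,\phi-\omega_-t).
\end{equation}
Since $N_k$ grows faster than every power of $j_k$, the function $f$ is smooth and all $\Gamma f$ lie in $L^2$. Let $\Psi$ be the retarded solution of $L\Psi=f$, and let $\psi$ be the difference of the retarded and advanced solutions. Then $\psi$ is regular, and it agrees with $\Psi$ in $\mathcal B$ and for $t^*\ge0$.

Apply Lemma \ref{lem:flux} to $\Psi$. By causality, $J_j$ and $G_j$ vanish for $t^*\le-C$, with $C$ independent of $j$. In particular $I_j^-=\mathcal O(j^{-\infty})$. In the exterior,
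\[
u_j\,Y_j(\theta,\phi^*-\omega_-t^*)=c_jw_j\,Y_j(\theta,\phi-\omega_-t).
\]
Integrating \eqref{eq:flux} over all $t^*$ and using \eqref{eq:gk} therefore gives
\[
(r_-^2+a^2)\big(I_{j_k}^++I_{j_k}^-\big)=\bar c_{j_k}N_k^{1/2}.
\]
The right side is unbounded by Lemma \ref{lem:interior}(3).
\end{proof}

\subsection{Generic parameters}
Combining the alternative with Section \ref{sect:mass} gives the main result.

\begin{theo}\label{theo:main}
Fix $\nu>0$ and a boundary condition as in Section \ref{subsect:bc}. Recall that $\Par_+=\Par$ in the Dirichlet case.
\begin{enumerate}\itemsep6pt
\item There is a set $\mathcal E\subset\Par_+$ of Hausdorff dimension at most one, meeting each line $a=\mathrm{const}$ in a set of Hausdorff dimension zero, with the following property. If $(a,M)\in\Par_+\setminus\mathcal E$, then every regular solution of \eqref{eq:KG} is bounded in $\mathcal B$ and extends continuously to the Cauchy horizon. In particular, this holds for all Cauchy data in $C_c^\infty(\Sigma)$ and Lebesgue almost every $(a,M)\in\Par_+$.
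\item For each $0<a<1$ there is a residual subset of $\{M:(a,M)\in\Par\}$ with the following property. If $M$ belongs to it and $(a,M)\in\Par_+$, then there is a compact set in $\Sigma$ such that the solutions which blow up are residual among those with smooth data supported in that set.
\end{enumerate}
\end{theo}
\begin{proof}
(1) Let $\mathcal E$ be the set of non-Diophantine parameters, and apply Theorems \ref{theo:dimension} and \ref{theo:alternative}.

(2) Take $M$, the interval $I$, and a sequence $j_k$ from Proposition \ref{prop:baire}. Fix a function $g\ge0$ in $C_c^\infty(I)$ with $\|g\|_{L^2}=1$, and let $g_k=\pm g$ according to the sign of $w_{j_k}$ on $I$. Then \eqref{eq:gk} holds with $N_k\ge e^{c\sqrt{j_k}}/C$.

Repeat the proof of Theorem \ref{theo:alternative}(2) with these functions. The source \eqref{eq:source} now has compact support. If $\chi$ is supported sufficiently close to zero, then the Cauchy data of $\psi$ on $\Sigma$ have compact support as well, and the same construction can be made in the left exterior. The category argument then applies in the closed subspace of solutions whose data are supported in a compact set containing both supports.
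\end{proof}

For the Dirichlet condition, $\mathcal E$ meets every line $a=\mathrm{const}$, so its Hausdorff dimension is exactly one. The Dirichlet case $\nu=1/2$ of Theorem \ref{theo:main}(1) contains the boundedness conjectured in \cite{Keh2}.

\appendix

\section{Proof of Lemma \ref{lem:positive}}\label{app:hardy}

By density it suffices to consider smooth $u$ vanishing for large $r$. Undoing the twist and using $b\ge0$,
\[
\mathfrak q(u)\ge\int_{r_+}^\infty\!\!\int_{\Sph}\big(\Delta|\pa_ru|^2+\mu\rho^2|u|^2\big)\,d\sigma\,dr.
\]
The bound $\mathfrak q(u)\ge\nu^2\|\rho u\|_{L^2}^2$ thus follows from the Hardy inequality
\begin{equation}\label{eq:hardy}
\int_{r_+}^\infty\Delta|u'|^2\,dr\ge\frac94\int_{r_+}^\infty(r^2+a^2)|u|^2\,dr.
\end{equation}

To prove \eqref{eq:hardy}, let $r=r_+x$ and $\alpha=a^2/r_+^2\in(0,1)$. Then
\[
\Delta'(r_+)=(3+\alpha)r_+^3+(1-\alpha)r_+,\qquad 1+a^2+2r_+^2\ge(2+2\alpha)r_+^2.
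\]
By \eqref{eq:Delta}, $\Delta\ge r_+^4\big((1-\alpha)D_0+\alpha D_1\big)$, where
\[
D_0=x^4-x,\qquad D_1=x^4+2x^2-4x+1.
\]
It is therefore enough to show that $\int_1^\infty D_i|u'|^2\,dx\ge\frac94\int_1^\infty(x^2+i)|u|^2\,dx$ for $i=0,1$. If $y$ is smooth and $y(1)=0$, then expanding $\int D_i|u'+yu/D_i|^2\,dx\ge0$ gives
\[
\int_1^\infty D_i|u'|^2\,dx\ge\int_1^\infty\Big(y'-\frac{y^2}{D_i}\Big)|u|^2\,dx.
\]
For $i=0$ take $y=\frac32(x^3-1)$, for which $y'-y^2/D_0=\frac94(x^2+x^{-1})$. For $i=1$ take $y=\frac32(x^3-1)+\frac34(x-1)$. With $z=x-1$,
\[
y'-\frac{y^2}{D_1}-\frac94(x^2+1)=\frac3{16}\cdot\frac{4z^3+4z^2-19z+16}{z^3+4z^2+8z+4}.
\]
The numerator is positive for $z\ge0$, because $4z^3+8\ge12z$ and $4z^2+4\ge8z$. \qed

\begin{thebibliography}{War2}

\bibitem[AB]{AB} W.~Arendt and C.~J.~K. Batty, \emph{Tauberian theorems and stability of one-parameter semigroups}, Trans. Amer. Math. Soc. \textbf{306} (1988).

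\bibitem[Car]{Car} B.~Carter, \emph{Hamilton--Jacobi and Schr\"odinger separable solutions of Einstein's equations}, Comm. Math. Phys. \textbf{10} (1968).

\bibitem[DL]{DL} M.~Dafermos and J.~Luk, \emph{The interior of dynamical vacuum black holes I: The $C^0$-stability of the Kerr Cauchy horizon}, arXiv:1710.01722.

\bibitem[DR]{DR} M.~Dafermos and I.~Rodnianski, \emph{Lectures on black holes and linear waves}, Clay Math. Proc. \textbf{17} (2013).

\bibitem[Dol]{Dol} D.~Dold, \emph{Unstable mode solutions to the Klein--Gordon equation in Kerr--anti-de Sitter spacetimes}, Comm. Math. Phys. \textbf{350} (2017).

\bibitem[Fra]{Fra} A.~Franzen, \emph{Boundedness of massless scalar waves on Kerr interior backgrounds}, Ann. Henri Poincar\'e \textbf{21} (2020).

\bibitem[Gan1]{Gan1} O.~Gannot, \emph{Elliptic boundary value problems for Bessel operators, with applications to anti-de Sitter spacetimes}, C. R. Math. Acad. Sci. Paris \textbf{356} (2018).

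\bibitem[Gan2]{Gan2} O.~Gannot, \emph{A global definition of quasinormal modes for Kerr--AdS black holes}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem[Gan3]{Gan3} O.~Gannot, \emph{Existence of quasinormal modes for Kerr--AdS black holes}, Ann. Henri Poincar\'e \textbf{18} (2017).

\bibitem[GW]{GW} O.~Gannot and M.~Wrochna, \emph{Propagation of singularities on AdS spacetimes for general boundary conditions and the holographic Hadamard condition}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[Hin]{Hin} P.~Hintz, \emph{Boundedness and decay of scalar waves at the Cauchy horizon of the Kerr spacetime}, Comment. Math. Helv. \textbf{92} (2017).

\bibitem[HV]{HV} P.~Hintz and A.~Vasy, \emph{Analysis of linear waves near the Cauchy horizon of cosmological black holes}, J. Math. Phys. \textbf{58} (2017).

\bibitem[Hol]{Hol} G.~Holzegel, \emph{Well-posedness for the massive wave equation on asymptotically anti-de Sitter spacetimes}, J. Hyperbolic Differ. Equ. \textbf{9} (2012).

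\bibitem[HS1]{HS1} G.~Holzegel and J.~Smulevici, \emph{Decay properties of Klein--Gordon fields on Kerr--AdS spacetimes}, Comm. Pure Appl. Math. \textbf{66} (2013).

\bibitem[HS2]{HS2} G.~Holzegel and J.~Smulevici, \emph{Quasimodes and a lower bound on the uniform energy decay rate for Kerr--AdS spacetimes}, Anal. PDE \textbf{7} (2014).

\bibitem[HW]{HW} G.~Holzegel and C.~Warnick, \emph{Boundedness and growth for the massive wave equation on asymptotically anti-de Sitter black holes}, J. Funct. Anal. \textbf{266} (2014).

\bibitem[Keh1]{Keh1} C.~Kehle, \emph{Uniform boundedness and continuity at the Cauchy horizon for linear waves on Reissner--Nordstr\"om--AdS black holes}, Comm. Math. Phys. \textbf{376} (2020).

\bibitem[Keh2]{Keh2} C.~Kehle, \emph{Diophantine approximation as Cosmic Censor for Kerr--AdS black holes}, Invent. Math. \textbf{227} (2022), 1169--1321.

\bibitem[KS]{KS} C.~Kehle and Y.~Shlapentokh-Rothman, \emph{A scattering theory for linear waves on the interior of Reissner--Nordstr\"om black holes}, Ann. Henri Poincar\'e \textbf{20} (2019).

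\bibitem[KV]{KV} C.~Kehle and M.~Van de Moortel, \emph{Strong cosmic censorship in the presence of matter: the decisive effect of horizon oscillations on the black hole interior geometry}, Anal. PDE \textbf{17} (2024).

\bibitem[LSW]{LSW} D.~Lafontaine, E.~Spence, and J.~Wunsch, \emph{For most frequencies, strong trapping has a weak effect in frequency-domain scattering}, Comm. Pure Appl. Math. \textbf{74} (2021).

\bibitem[LO]{LO} J.~Luk and S.-J. Oh, \emph{Proof of linear instability of the Reissner--Nordstr\"om Cauchy horizon under scalar perturbations}, Duke Math. J. \textbf{166} (2017).

\bibitem[LV]{LV} Yu.~I. Lyubich and Q.~P. V\~u, \emph{Asymptotic stability of linear differential equations in Banach spaces}, Studia Math. \textbf{88} (1988).

\bibitem[Vas]{Vas} A.~Vasy, \emph{The wave equation on asymptotically anti de Sitter spaces}, Anal. PDE \textbf{5} (2012).

\bibitem[War1]{War1} C.~Warnick, \emph{The massive wave equation in asymptotically AdS spacetimes}, Comm. Math. Phys. \textbf{321} (2013).

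\bibitem[War2]{War2} C.~Warnick, \emph{On quasinormal modes of asymptotically anti-de Sitter black holes}, Comm. Math. Phys. \textbf{333} (2015).

\bibitem[Weg]{Weg} F.~Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B \textbf{44} (1981).

\end{thebibliography}

\end{document}
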